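\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{definiz}[theo]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\de}{\partial}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Symmetrization without convexity]{Symmetrization for Hessian equations without convexity of the level sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a sharp P\'olya-Szeg\H o inequality and a Talenti comparison result for the $k$-Hessian operator on every smooth strictly $(k-1)$-convex domain of $\R^n$, with no convexity assumption on the level sets. On convex or star-shaped domains they hold for the classical symmetrization of Talenti and Tso. We deduce the Faber-Krahn and Saint-Venant inequalities for all $k$. For $k=2$ we also treat anisotropic operators.
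\end{abstract}
\maketitle

\section{Introduction}

Let $\Omega$ be a bounded open set of $\R^n$, let $2\le k\le n$, and let $u$ be a negative solution of
\begin{equation}\label{pb}
\sigma_k(\nabla^2u)=f\ \text{ in }\Omega,\qquad u=0\ \text{ on }\de\Omega,
\end{equation}
where $\sigma_k$ is the $k$-th elementary symmetric function of the eigenvalues. Denote by $\zeta_j(G)$ the radius of the ball having the same $j$-th quermassintegral as $G$. Replacing each set $\{u<t\}$ with the centered ball of radius $\zeta_{k-1}(\{u<t\})$ gives a radial function $u^\star$ on a ball $\Omega^\star$. Talenti \cite{Ta}, for $n=k=2$, and Tso \cite{Tso} showed that for convex $u$
\begin{equation}\label{tal}
v\le u^\star\le0\quad\text{in }\Omega^\star,
\end{equation}
where $v$ is the radial solution in $\Omega^\star$ whose datum is the spherically decreasing rearrangement $f^\#$ of $f$. Moreover,
\begin{equation}\label{ps}
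\int_\Omega(-u)\,\sigma_k(\nabla^2u)\,dx\ge\int_{\Omega^\star}(-u^\star)\,\sigma_k(\nabla^2u^\star)\,dx .
\end{equation}
Della Pietra and Gavitone \cite{DG} proved anisotropic versions of \eqref{tal} and \eqref{ps} for $n=k=2$, and with Xia \cite{DGX} they extended them to all $n$ and $k$. Quantitative forms are given in \cite{MS,PS}.

All these results require convex sublevel sets. This is automatic for $k=n$. For $k<n$, ellipticity only gives weakly $(k-1)$-convex sublevel sets, and convexity can fail even if $\Omega$ is uniformly convex (see \cite{LMQS}). Trudinger \cite{Tr2} formulated the symmetrization theory in this wider class, on the basis of the inequality
\begin{equation}\label{af}
\zeta_{k-1}(G)\le\zeta_k(G)\quad\text{for $(k-1)$-convex }G
\end{equation}
stated in \cite{Tr1}. However, the proof of \eqref{af} is incomplete (see \cite{GL}). The inequality is known for star-shaped sets \cite{GL}, for certain spiral-star-shaped or axisymmetric sets \cite{Li,SW}, and, if $k=2$, for outward minimizing sets (Huisken; see \cite{GL,AFM}). Very recently it was proved for $n=3$ (see for instance \cite{LL2}), and for $k=n-1$ when $\de G$ is diffeomorphic to a sphere \cite{LL1}. For $3\le k\le n-1$ these results do not cover the sublevel sets of $u$, even when $\Omega$ is a ball.

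Our purpose is to remove the assumption on the level sets. We obtain the following results.
\begin{itemize}
\item If $\Omega$ is convex, or star-shaped and $(k-1)$-convex, then \eqref{tal} and \eqref{ps} hold for all admissible functions, for every $n$ and $k$ (Theorems \ref{thps} and \ref{thcomp}).
\item On an arbitrary $(k-1)$-convex $\Omega$ they hold with the same $\Omega^\star$ and $v$, for a symmetrand whose sublevel sets have radii between $\zeta_0(\{u<t\})$ and $\zeta_{k-1}(\{u<t\})$. This yields the sharp $L^p$ estimates for \eqref{pb}, and the Faber-Krahn and Saint-Venant inequalities with their equality cases (Corollary \ref{fk}).
\item For $k=2$ the anisotropic results of \cite{DG,DGX} hold for smooth norms in every dimension without convexity of the level sets, if $\Omega$ is convex or just outward minimizing (Theorem \ref{thani}). This part is a rather direct application of an inequality of Xia and Yin \cite{XY}.
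\end{itemize}
We do not prove \eqref{af} in general, which is why the symmetrand is modified in the second item. The anisotropic case with $3\le k\le n-1$ is also left open.

The main tool is a substitute for \eqref{af}, Theorem \ref{geo}. It implies the sharp inequality $\zeta_0(G)\le\zeta_k(G)$ for all $(k-1)$-convex sets (Corollary \ref{chain}). This was proved in \cite{AFM} for $k=2$, and in \cite{CW,Qiu} for $k$-convex sets. A recent preprint \cite{WY} studies higher order Minkowski inequalities by means of potentials. We have not been able to consult it, and cannot exclude an overlap with these geometric statements.

The idea of the proof is that the sublevel sets of a function are the slices of one long star-shaped set of $\R^{n+1}$, whatever their topology. We replace this set by a $(k-1)$-convex envelope and let it evolve by the smooth flow of Gerhardt and Urbas. As the length tends to infinity, the monotonicity formula of Guan and Li \cite{GL} holds slice by slice, with the sharp constant of $\R^n$. The use of a stretched extra variable is suggested by the elliptic regularization of \cite{HI}.

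Section 2 collects the notation and the results that we quote. Section 3 contains the geometric inequalities. In Section 4 we construct the symmetrand and prove \eqref{ps}. Section 5 deals with comparison results and with the anisotropic case.

\section{Notation and preliminaries}

Throughout, $m=k-1\in\{1,\dots,n-1\}$, $B_\rho$ is the centered ball of $\R^n$ with radius $\rho$, $\omega=|B_1|$ and $c_k=\binom nk\omega$. We omit the surface measure in integrals over hypersurfaces.

\subsection{Curvatures and quermassintegrals}
For a symmetric $N\times N$ matrix $A$ we put $\sigma_0=1$, and $\sigma_j=0$ if $j<0$ or $j>N$. The Newton tensors are $T_{-1}=0$ and $T_j=\sigma_jI-AT_{j-1}$. We use the following standard facts (see \cite{CNS3,GL,Re}):
\[
\tr T_j=(N-j)\sigma_j,\qquad \tr(AT_j)=(j+1)\sigma_{j+1},\qquad T_j(\xi,\xi)=\sigma_j(A|_{\xi^\perp})\ \text{ if }|\xi|=1,
\]
\begin{equation}\label{newton}
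(j+1)\,\sigma_{j+1}\sigma_{j-1}\le\frac{j(N-j)}{N-j+1}\,\sigma_j^2 .
\end{equation}
The cone $\Gamma_j=\{\sigma_1>0,\dots,\sigma_j>0\}$ is convex. If $A\in\Gamma_j$, then $A|_{\xi^\perp}\in\Gamma_{j-1}$, so that $0<T_i\le N\sigma_iI$ for $0\le i<j$. Adding a nonnegative matrix to $A\in\Gamma_j$ keeps it in $\Gamma_j$ and does not decrease $\sigma_j$ or $\sigma_j/\sigma_{j-1}$.

A bounded open set $G$ with smooth boundary and outer normal $\nu$ is called \emph{$j$-convex} if its shape operator $A=\nabla\nu$ lies in the open cone $\Gamma_j$. There is no condition for $j=0$, and $G$ may be disconnected. It is \emph{star-shaped} if $x\cdot\nu>0$ on $\de G$. For $G\subset\R^n$ we write $h_j=\sigma_j(A)/\binom{n-1}j$ and
\[
\omega\,\zeta_0(G)^n=|G|,\qquad n\omega\,\zeta_j(G)^{n-j}=\int_{\de G}h_{j-1},\quad1\le j\le n-1 .
\]
As usual, $\zeta_j$ extends by continuity to convex bodies. For a bounded set $E$ we define the \emph{outer radii}
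\[
\hat\zeta_j(E)=\inf\{\zeta_j(G):\ G\supset E,\ G\text{ is $(j-1)$-convex}\}.
\]

Let $w$ be a smooth Morse function, $t$ a regular value with $\{w\le t\}$ compact, and $h_m(x)$ the curvature of the level set of $w$ through $x$. Then
\begin{equation}\label{reilly}
\int_{w<t}\sigma_k(\nabla^2w)\,dx=\frac{c_k}{n\omega}\int_{w=t}h_m|\nabla w|^k,\qquad
\frac{n-m}{n\omega}\int_{w<t}h_m\,dx=\zeta_m(\{w<t\})^{n-m}.
\end{equation}
These are Reilly's formulas. They follow from the divergence structure of $\sigma_k(\nabla^2w)$ and of $\sigma_m(\nabla(\nabla w/|\nabla w|))$. In the second one, a sphere of radius $\eps$ around a critical point contributes $O(\eps^{n-m})$.

\subsection{Hypersurfaces of $\R^{n+1}$}
We quote two existence theorems.

\begin{theo}[Caffarelli, Nirenberg, Spruck \cite{CNS4}]\label{cns}
Let $0<r_1<1<r_2$, and let $\psi$ be smooth and positive in $\{r_1\le|X|\le r_2\}\subset\R^{n+1}$. Suppose that $|X|^m\psi$ is nonincreasing along rays, is at least $\binom nm$ for $|X|=r_1$, and is at most $\binom nm$ for $|X|=r_2$. Then there is a star-shaped $m$-convex set whose boundary lies in the annulus and satisfies $\sigma_m=\psi(X)$.
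\end{theo}

\begin{theo}[Gerhardt \cite{Ge}, Urbas \cite{Ur}]\label{gu}
Let $D\subset\R^{n+1}$ be star-shaped and $m$-convex. The flow
\begin{equation}\label{flow}
\de_tX=q\,\nu,\qquad q=\sigma_{m-1}/\sigma_m,
\end{equation}
starting from $\de D$ has a smooth solution $M^t=\de D^t$ for all $t\ge0$. Each $D^t$ is star-shaped and $m$-convex, and $e^{-mt/(n-m+1)}M^t$ converges to a centered sphere.
\end{theo}

Write $X=(x,z)\in\R^n\times\R$. On a closed hypersurface let $s=\nu_{n+1}$, and let $e=\nabla z$ and $Y=\nabla(|x|^2/2)$ be tangential gradients. Then
\[
|e|^2=1-s^2,\quad\nabla s=Ae,\quad\nabla e=-sA,\quad\nabla Y=I-e\otimes e-(x\cdot\nu)A,\quad\dive T_j=0 .
\]
Let $\eta=\eta(z)$ and $\phi=\phi(s)$ be smooth. Integrating $\dive(\eta\phi T_{j-1}e)$ we get
\begin{equation}\label{I1}
\int\eta\phi'\,T_j(e,e)=\int\eta\,[(1-s^2)\phi'-js\phi]\,\sigma_j+\int\eta'\phi\,T_{j-1}(e,e).
\end{equation}
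Integrating $\dive(\eta T_{j-1}Y)$, and using \eqref{I1} with $\phi=s$ and index $j-1$, we get
\begin{equation}\label{I2}
j\int\eta\,(x\cdot\nu)\,\sigma_j=\int\eta\,(n-j+js^2)\,\sigma_{j-1}+\int\eta'\,[T_{j-1}(Y,e)-sT_{j-2}(e,e)].
\end{equation}
In particular, on the boundary of an $m$-convex set contained in $\overline B_\rho\times\R$,
\begin{equation}\label{lower}
\int\sigma_{j-1}\le n\rho\int\sigma_j,\qquad1\le j\le m .
\end{equation}

\section{Isoperimetric inequalities for level sets}

\subsection{Long hypersurfaces}
Put $a=m/(n-m)$. On the cylinder $\de B_\rho\times\R$ we have $q=a\rho$ and $(m+1)q\sigma_{m+1}=a(n-m-1)\sigma_m$. Newton's inequality in $n$ variables only gives a larger constant. The next lemma estimates the excess.

\begin{lemma}\label{alg}
Let $A\in\Gamma_m$ be an $n\times n$ matrix, and let $Q(\xi)=(qT_{m-1}-T_{m-2})(A\xi,A\xi)$. Then $Q\ge0$ and, for $|\xi|=1$ and $\eps>0$,
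\[
(m+1)\,q\,\sigma_{m+1}\le\big(a(n-m-1)+\eps\big)\sigma_m+\frac{C(m)}\eps\,Q(\xi).
\]
\end{lemma}

\begin{proof}
Since $Q$ is diagonal in an eigenbasis of $A$, we may assume $A\xi=\lambda\xi$. Let $\bar\sigma_j=\sigma_j(A|_{\xi^\perp})$. Then $\sigma_j=\bar\sigma_j+\lambda\bar\sigma_{j-1}$, $\bar\sigma_{m-1}>0$ and $\bar\sigma_{m-2}\ge0$. Set
\[
\alpha=\frac{\lambda\bar\sigma_{m-1}}{\sigma_m},\qquad b=1-\frac{\bar\sigma_m\bar\sigma_{m-2}}{\bar\sigma_{m-1}^2},\qquad\theta=\frac{a(n-m-1)}{m+1}\in[0,1).
\]
Direct substitution gives
\[
\bar\sigma_m=(1-\alpha)\sigma_m,\qquad q\,\bar\sigma_m/\bar\sigma_{m-1}=1-b\alpha,\qquad Q(\xi)=b\alpha^2\sigma_m .
\]
By \eqref{newton} with $N=n-1$, we have $b\ge1/m$ and $\bar\sigma_{m+1}\le\theta\bar\sigma_m^2/\bar\sigma_{m-1}$. Hence
\[
q\sigma_{m+1}\le\frac{q\bar\sigma_m}{\bar\sigma_{m-1}}(\theta\bar\sigma_m+\lambda\bar\sigma_{m-1})
=(1-b\alpha)\big(\theta+(1-\theta)\alpha\big)\sigma_m\le\big(\theta+(1-\theta)\alpha-\theta b\alpha\big)\sigma_m .
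\]
If $\alpha<0$, then $\bar\sigma_m>0$ and so $b\le1$. Thus in all cases the right-hand side is at most $(\theta+|\alpha|)\sigma_m$. We conclude by Young's inequality, since $\alpha^2\sigma_m\le mQ(\xi)$.
\end{proof}

We also need Alexandrov's reflection, in the spirit of Chow and Gulliver \cite{CG}.

\begin{lemma}\label{refl}
Let $D^t$ be as in Theorem \ref{gu}, let $P$ be a closed half-space, and let $X\mapsto X'$ be the reflection in $\de P$. If $(\overline{D^t}\cap P)'\subset\overline{D^t}$ holds for $t=0$, then it holds for all $t\ge0$.
\end{lemma}

\begin{proof}
Define $\tau=0$ on $\overline D$ and $\tau=t$ on $M^t$. Then $\tau$ is continuous, it is smooth outside $\overline D$ with $|\nabla\tau|=\sigma_m/\sigma_{m-1}$, and $\tau=c\log|X|+O(1)$ at infinity, with $c>0$. Let $\tilde\tau(X)=\tau(X')$. We must show that $\tilde\tau\le\tau$ in $P$. Otherwise, for small $\eps>0$, the function $\tilde\tau-(1+\eps)\tau$ has a positive maximum at an interior point $X$ of $P$. Then $X'\notin\overline D$, hence $X\notin\overline D$. At $X$ we have $\nabla\tilde\tau=(1+\eps)\nabla\tau$, and the shape operators of the two level sets satisfy $\tilde A\le A$. The monotonicity of $\sigma_m/\sigma_{m-1}$ gives $|\nabla\tilde\tau|\le|\nabla\tau|$, a contradiction.
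\end{proof}

Consider now star-shaped $m$-convex sets $D_L\subset\R^{n+1}$, indexed by a sequence $L\to\infty$. Assume that, for some constants $R_0$ and $C$,
\begin{itemize}
\item[(S1)] $D_L\subset B_{R_0}\times\R$;
\item[(S2)] if $(x,z)\in\overline D_L$ and $|z'|\le|z|$, then $(x,z')\in\overline D_L$;
\item[(S3)] $\int_{\de D_L}\sigma_m\le CL$ and $\int_{\de D_L}|s|\,\sigma_m\le C$.
\end{itemize}
By \eqref{lower}, after passing to a subsequence there are finite measures $\pi_0,\dots,\pi_m$ on $(0,\infty)$ such that
\begin{equation}\label{pi}
\frac1L\int_{\de D_L}\chi(z/L)\,\sigma_j\longrightarrow n\omega\binom{n-1}j\int\chi\,d\pi_j\qquad\text{for all }\chi\in C_c(0,\infty).
\end{equation}
Let $p_j$ be the density of the absolutely continuous part of $\pi_j$.

\begin{prop}\label{long}
We have $p_m\ge p_{m-1}^{(n-m-1)/(n-m)}$ almost everywhere in $\{p_{m-1}>0\}$.
\end{prop}

\begin{proof}
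Let $D_L$ evolve by \eqref{flow} for $0\le t\le\ell$, where $\ell$ is a fixed integer. Constants may depend on $\ell$, but not on $L$.

\emph{Step 1: evolution formulas.} Along the flow $\de_tz=qs$, $\de_ts=-\nabla q\cdot e$, and
\[
\de_t(\sigma_j\,d\mathcal H^n)=[(j+1)q\sigma_{j+1}-\dive(T_{j-1}\nabla q)]\,d\mathcal H^n .
\]
Integrating by parts, we obtain
\begin{equation}\label{E1}
\frac d{dt}\int\eta\,\sigma_j=\int q\,[(j+1)\eta\,\sigma_{j+1}+(j+1)\eta's\,\sigma_j-\eta''T_{j-1}(e,e)]
\end{equation}
and
\begin{align*}
\frac d{dt}\int\phi\,\sigma_m&=\int[(m+1)\phi\,q\sigma_{m+1}-\phi'T_m(e,\nabla q)]\\
&=\int q\,[(m+1)(\phi-s\phi')\sigma_{m+1}+\phi''T_m(Ae,e)].
\end{align*}
The recursion for $T_j$ gives $qT_m(Ae,e)=T_{m-1}(Ae,e)-Q(e)$. Integrating $\dive(\phi'T_{m-1}e)$ gives $\int\phi''T_{m-1}(Ae,e)=m\int s\phi'\sigma_m$. Finally, $(m+1)q\sigma_{m+1}\le m\sigma_m$ by \eqref{newton}. Therefore
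\begin{equation}\label{E2}
\frac d{dt}\int\phi\,\sigma_m\le m\int\phi\,\sigma_m-\int\phi''Q(e)\qquad\text{whenever }\phi-s\phi'\ge0 .
\end{equation}

\emph{Step 2: estimates.} At a maximum point of $|x|$ on $M^t$, comparison with the tangent cylinder gives $q\le a|x|$. So $|x|\le R_0e^{at}$ on $M^t$. We claim that
\begin{equation}\label{mass}
\int_{M^t}\sigma_j\le CL,\qquad\int_0^\ell\!\!\int_{M^t}q\,\sigma_j\le CL,\qquad0\le j\le m .
\end{equation}
The first bound follows from \eqref{E2} with $\phi=1$ and from \eqref{lower}. The second follows from the first, because $j\int q\sigma_j=\frac d{dt}\int\sigma_{j-1}$ for $j\ge1$, while $\int q$ is the derivative of $|D^t|=\frac1n\int x\cdot\nu$.

Now take $\phi=(s^2+\delta^2)^{1/2}$ in \eqref{E2}. By (S3),
\[
\int_{M^t}|s|\,\sigma_m+\int_0^t\!\!\int\frac{\delta^2\,Q(e)}{(s^2+\delta^2)^{3/2}}\le C(1+\delta L).
\]
Letting $\delta\to0$ gives $\int_{M^t}|s|\sigma_m\le C$. With the choice $\delta=L^{-1/2}$ we then obtain
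\[
\int_{M^t\cap\{|s|>\delta\}}\sigma_m\le C\sqrt L,\qquad\int_0^\ell\!\!\int_{M^t\cap\{|s|\le\delta\}}Q(e)\le C .
\]
Where $|s|>\delta$ we use $(m+1)q\sigma_{m+1}\le m\sigma_m$. Elsewhere we use Lemma \ref{alg} with $\xi=e/|e|$ and $\eps=\delta$. This gives
\begin{equation}\label{excess}
\int_0^\ell\!\!\int_{M^t}\big[(m+1)q\sigma_{m+1}-a(n-m-1)\sigma_m\big]^+\le C\sqrt L .
\end{equation}

Along a further subsequence, define $\pi_j^\ell$ and $p_j^\ell$ as in \eqref{pi}, with $M^\ell$ in place of $\de D_L$. Apply \eqref{E1} for $j=m-1$ and $j=m$, with $\eta=\chi(z/L)$ and $0\le\chi\in C_c^\infty(0,\infty)$. By \eqref{mass}, the terms containing $\eta'$ and $\eta''$ are bounded in $L^1(0,\ell)$ uniformly in $L$. We integrate in time, divide by $L$, and use $q\sigma_m=\sigma_{m-1}$ and \eqref{excess}. Since $m=a(n-m)$, in the limit
\begin{equation}\label{growth}
\pi_{m-1}^\ell=e^{a(n-m)\ell}\,\pi_{m-1},\qquad\pi_m^\ell\le e^{a(n-m-1)\ell}\,\pi_m .
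\end{equation}

\emph{Step 3: the slices become round.} For $y>0$ let $\rho_L(y)$ be the maximum of $|x|$ on the slice $\overline{D^\ell}\cap\{z=Ly\}$, and $0$ if the slice is empty. By (S2) and Lemma \ref{refl} with $P=\{z\ge c\}$, $c>0$, the function $\rho_L$ is nonincreasing. So we may assume that $\rho_L\to\rho$ pointwise.

If $(x,z)\in\overline{D^\ell}$ and $|\tilde x|<|x|-2R_0$, the half-space of points at least as close to $(x,z)$ as to $(\tilde x,z)$ does not meet $\overline D_L$. By Lemma \ref{refl}, $(\tilde x,z)\in\overline{D^\ell}$. Hence the slice contains the ball of radius $(\rho_L-2R_0)^+$, and the coarea formula gives the first of the inequalities
\begin{equation}\label{round}
p_0^\ell\ge\big((\rho-2R_0)^+\big)^{n-1},\qquad p_{j-1}^\ell\le\rho\,p_j^\ell\quad(1\le j\le m),\qquad\text{a.e.}
\end{equation}
For the others, divide \eqref{I2} by $L$, with $\eta=\chi(z/L)$. In the limit we get $\pi^\ell_{j-1}\le\rho(y_0)\pi_j^\ell$ on $(y_0,\infty)$ for every $y_0>0$, and $\rho$ is continuous almost everywhere.

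Fix a point $y$ at which \eqref{round} and the density form of \eqref{growth} hold for every integer $\ell$, and at which $p_{m-1}=r^{n-m}$ with $r>0$. Put $r_\ell=e^{a\ell}r$. Then $p^\ell_{m-1}=r_\ell^{n-m}$, and
\[
\big((\rho-2R_0)^+\big)^{n-1}\le\rho^{m-1}r_\ell^{n-m},\qquad r_\ell^{n-m}\le\rho\,e^{a(n-m-1)\ell}p_m .
\]
As $\ell\to\infty$, the first inequality gives $\rho\le(1+o(1))r_\ell$. The second then gives $p_m\ge r^{n-m-1}$.
\end{proof}

\subsection{The $m$-convex envelope}
The penalization in the next proof is modelled on the one used by Berman \cite{Be} for plurisubharmonic envelopes.

\begin{lemma}\label{env}
Let $O\subset\R^{n+1}$ be star-shaped and symmetric in $z$, with $zs\ge cz^2$ on $\de O$ for some $c>0$. Let $\mathcal E\supset O$ be a centered ellipsoid. Then there are star-shaped $m$-convex sets $K_i$ satisfying {\rm(S2)}, with $O\subset K_i\subset2\mathcal E$, and a Borel function $\vartheta\colon\de O\to[0,1]$, such that
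\[
\int_{\de K_i}\Theta(X,\nu)\,\sigma_m\longrightarrow\int_{\de O}\Theta(X,\nu)\,\vartheta\,\sigma_m^+\qquad\text{for every continuous }\Theta .
\]
\end{lemma}

\begin{proof}
Let $\gamma$ be the gauge of $O$, that is, the positively $1$-homogeneous function equal to $1$ on $\de O$. Choose smooth positive $0$-homogeneous functions $\Psi_i$, even in $z$, with $\sigma_m^+\le\Psi_i\le\sigma_m^++1/i$ on $\de O$. On $\de O$ we have $z\gamma_z\ge c'z^2$ with $c'>0$, and $|z\,\de_z\log\Psi_i|\le C_iz^2$. So we can fix $\beta_i\ge n+i$ such that
\[
\psi_i=\Psi_i\,\gamma^{-\beta_i}
\]
is nonincreasing in $|z|$. Theorem \ref{cns}, in a large annulus, gives a star-shaped $m$-convex $K_i$ with $\sigma_m=\psi_i$ on $\de K_i$. If $\gamma_i$ is its gauge, the level set of $\gamma_i$ through $X$ satisfies
\begin{equation}\label{lev}
\sigma_m=\gamma_i(X)^{\beta_i-m}\,\psi_i(X)\quad\text{at }X .
\end{equation}

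\emph{Inclusions.} At a maximum point $X\in\de O$ of $\gamma_i/\gamma$, comparison of the level sets gives $\gamma_i^{\beta_i-m}\Psi_i\le\sigma_m(\de O)\le\Psi_i$. Thus $\gamma_i\le\gamma$, that is, $O\subset K_i$. Let $\lambda\mathcal E$ be the smallest dilate of $\mathcal E$ containing $K_i$. At a contact point $\gamma\ge\lambda$, so that $\lambda^{-m}\min_{\de\mathcal E}\sigma_m\le\psi_i\le C\lambda^{-\beta_i}$. Hence $\lambda<2$ for large $i$.

\emph{Property} (S2). Let $X'$ be the reflection of $X$ in $\{z=c\}$. At an interior positive maximum of $\gamma_i(X')/\gamma_i(X)$, \eqref{lev} gives
\[
\gamma_i(X')^{\beta_i-m}\psi_i(X')\le\gamma_i(X)^{\beta_i-m}\psi_i(X).
\]
For $c=0$ the ratio is $0$-homogeneous, and we deduce that $\gamma_i$ is even in $z$. For $c>0$, consider the ratio in $\{z\ge c\}$, where $\psi_i(X')\ge\psi_i(X)$. It equals $1$ on the boundary, tends to $1$ at infinity, and has no interior maximum greater than $1$. So $\gamma_i$ is nondecreasing in $|z|$.

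\emph{Convergence.} Let $N=\nabla\gamma/|\nabla\gamma|$ and $N_i=\nabla\gamma_i/|\nabla\gamma_i|$. Since $\dive N_i>0$, the area of $\de K_i$ is at most that of $\de(2\mathcal E)$. On $\de K_i$ the curvature $\sigma_m=\psi_i$ is bounded, and it tends to $0$ uniformly where $\gamma\ge1+\delta$. Let $\chi$ be a nonincreasing cutoff, equal to $1$ up to $1+\delta$ and to $0$ beyond $1+2\delta$. Then
\[
\int_{\de K_i}\chi(\gamma)(1-N\cdot\nu)=\int_{\R^{n+1}\setminus K_i}\dive\big(\chi(\gamma)(N-N_i)\big)\,dX\le\int_{1\le\gamma\le1+2\delta}|\dive N|\,dX\le C\delta .
\]
Hence, along a subsequence, the images of the measures $\sigma_m\,d\mathcal H^n$ under $(X,\nu)$ converge weakly to a measure carried by $\{(X,N(X)):X\in\de O\}$. For a continuous $0$-homogeneous $\xi\ge0$, radial projection gives
\[
\int_{\de K_i}\xi\,\sigma_m\,X\cdot\nu=\int_{\de O}\xi\,\Psi_i\,\gamma_i^{\beta_i-n-1}\,X\cdot N\le\int_{\de O}\xi\,\Psi_i\,X\cdot N .
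\]
So the limit measure is at most $\sigma_m^+\,d\mathcal H^n$ on $\de O$.
\end{proof}

\subsection{The inequality}

\begin{theo}\label{geo}
Let $w\in C^\infty(\R^n)$ be a Morse function such that $w\to+\infty$ at infinity and $x\cdot\nabla w>0$ for large $|x|$. Put $E_t=\{w<t\}$. There is a Borel function $g$ on $E_1$, with $0\le g\le h_m^+$ a.e., such that the function $r\ge0$ defined by
\begin{equation}\label{defr}
r(t)^{n-m}=\frac{n-m}{n\omega}\int_{E_t}g\,dx,\qquad t<1,
\end{equation}
has the following properties:
\begin{itemize}
\item[(a)] $r(t)\ge\hat\zeta_m(E_t)$ for every $t$;
\item[(b)] $\displaystyle\int_{w=t}g\ge n\omega\,r(t)^{n-m-1}$ for almost every $t$ with $r(t)>0$.
\end{itemize}
If $\nabla^2w\in\Gamma_{m+1}$ in all of $\R^n$, we can take $g=h_m$.
\end{theo}

\begin{proof}
\emph{Step 1: the sets $D_L$.} Fix $\Lambda>1$, larger than all the critical values, such that $x\cdot\nabla w+2(\Lambda-w)>0$ on $\overline E_\Lambda$. Put
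\[
W(x,z)=w(x)+z^2/L^2,\qquad O_L=\{W<\Lambda\}.
\]
Then $X\cdot\nabla W>0$ on $\de O_L$. Lemma \ref{env} applies to $O_L$, with $2\mathcal E=\{|x|^2+z^2/L^2<R_0^2\}$ and $R_0$ independent of $L$. Let $\vartheta_L$ be the resulting function. If $\nabla^2w\in\Gamma_{m+1}$, then $\nabla^2W\in\Gamma_{m+1}$ and $O_L$ is $m$-convex. In that case we simply take $K_i=O_L$ and $\vartheta_L=1$.

The upper half of $\de O_L$ is the graph of $Ly(x)$ over $E_\Lambda$, where $y(x)=\sqrt{\Lambda-w(x)}$. On it,
\[
s\,d\mathcal H^n=dx,\qquad\frac1L\,d\mathcal H^n=\frac{|\nabla W|}{2y}\,dx,\qquad|\sigma_m|\le C|\nabla W|^{-m}\le C|\nabla w|^{-m}.
\]
The function $|\nabla w|^{-m}/y$ is integrable in $E_\Lambda$, because $w$ is Morse, $m<n$, and $\Lambda$ is a regular value. As $L\to\infty$ we have $|\nabla W|/(2y)\to|\nabla y|$ and $\sigma_m\to\binom{n-1}mh_m$ almost everywhere. Along a subsequence $\vartheta_L\rightharpoonup\vartheta$ weakly$^*$ in $L^\infty(E_\Lambda)$. Put $g=\vartheta h_m^+$, and define $r(t)$ by \eqref{defr} for all $t<\Lambda$.

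For each $L$ let $D_L=K_i$ with $i=i(L)$ large enough. By Lemma \ref{env} and dominated convergence, (S1)--(S3) hold and, for every smooth $\xi$ vanishing on $(-\infty,0]$,
\begin{equation}\label{lim}
\begin{split}
\frac1L\int_{\de D_L}\xi(z/L)\,\sigma_m&\longrightarrow\binom{n-1}m\int_{E_\Lambda}\xi(y)\,g\,|\nabla y|\,dx,\\
\int_{\de D_L}\xi(z/L)\,s\,\sigma_m&\longrightarrow\binom{n-1}m\int_{E_\Lambda}\xi(y)\,g\,dx .
\end{split}
\end{equation}

\emph{Step 2: proof of} (b). The first limit and the coarea formula give
\[
n\omega\,p_m(y)=\int_{w=\Lambda-y^2}g\qquad\text{for a.e. }y>0 .
\]
To find $p_{m-1}$, let $\chi\in C_c^\infty(0,\infty)$ and $\xi(y)=\int_0^y\chi$. We apply \eqref{I1} first with $\phi=1$, $j=m$, and then with $\phi=s$, $j=m-1$:
\[
m\int\xi(z/L)\,s\,\sigma_m=\frac1L\int\chi(z/L)\,T_{m-1}(e,e)=\frac1L\int\chi(z/L)(1-ms^2)\,\sigma_{m-1}+O(1/L).
\]
We have $zs\ge0$ by (S2). Moreover $\int zs\,\sigma_{m-1}\le CL$. Indeed, this integral is $|D_L|$ if $m=1$, and it is $\frac1{m-1}\int T_{m-2}(e,e)$ if $m\ge2$, by \eqref{I1}. So the term containing $s^2$ is $O(1/L)$ as well. The second limit in \eqref{lim} and Fubini's theorem now give
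\begin{equation}\label{ident}
\pi_{m-1}=r(\Lambda-y^2)^{n-m}\,dy .
\end{equation}
Thus (b) follows from Proposition \ref{long}.

\emph{Step 3: proof of} (a). For $0\le j\le m-1$, use \eqref{I1} with
\[
\phi(s)=\int_0^s(1+\eps-\tau^2)^{-(j+1)/2}\,d\tau .
\]
The function $(1+\eps-s^2)\phi'-js\phi$ has derivative $-s\phi'-j\phi$. Hence it is largest at $s=0$, where it is at most $1+\eps$. Also $|\phi|\le\frac\pi2|e|^{-j}$. Put $J_j=T_j(e,e)|e|^{-j-1}$, and $J_j=0$ where $e=0$. Letting $\eps\to0$ we get, for $\eta\ge0$,
\[
\int\eta\,J_j\le\int\eta\,\sigma_j+\frac\pi2\int|\eta'|\,J_{j-1}.
\]
The choice $\eta=1$ gives $\int J_j\le CL$. Then the choice $\eta=\chi(z/L)$, $\chi\ge0$, gives
\[
\int\chi(z/L)\,J_{m-1}\le\int\chi(z/L)\,\sigma_{m-1}+C .
\]
For almost every $z$, the slice $G_z=\{x:(x,z)\in D_L\}$ is smooth, with shape operator $|e|^{-1}A|_{e^\perp}$. So it is $(m-1)$-convex, and it contains $E_{\Lambda-z^2/L^2}$. By the coarea formula, the left-hand side above equals
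\[
n\omega\binom{n-1}{m-1}\int\chi(z/L)\,\zeta_m(G_z)^{n-m}\,dz .
\]
Dividing by $L$ and using \eqref{ident}, we obtain (a) for almost every $t$. It holds for every $t$ because $r$ is continuous and $\hat\zeta_m$ is monotone under inclusion.
\end{proof}

\begin{cor}\label{chain}
For every bounded open set $E\subset\R^n$,
\[
\zeta_0(E)\le\hat\zeta_1(E)\le\hat\zeta_2(E)\le\dots\le\hat\zeta_{n-1}(E).
\]
In particular, $\zeta_0(G)\le\hat\zeta_{k-1}(G)\le\zeta_k(G)$ for every $(k-1)$-convex set $G$, if $2\le k\le n-1$.
\end{cor}

\begin{proof}
The first inequality follows from the isoperimetric inequality. Let $G\supset E$ be $m$-convex, with $m\le n-2$. Choose $w$ as in Theorem \ref{geo} with $G=E_0$ and with $0$ a regular value. Letting $t\downarrow0$ in (a) and (b), we get $\zeta_{m+1}(G)\ge\hat\zeta_m(G)\ge\hat\zeta_m(E)$.
\end{proof}

\section{Symmetrization with respect to quermassintegrals}

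From now on $\Omega$ is either a $(k-1)$-convex set or a bounded convex open set. We put $R=\zeta_{k-1}(\Omega)$ and $\Omega^\star=B_R$. The admissible functions are those in
\[
\Phi_0(\Omega)=\big\{u\in C^2(\Omega)\cap C(\overline\Omega):\ u<0\text{ and }\nabla^2u\in\overline\Gamma_k\text{ in }\Omega,\ u|_{\de\Omega}=0,\ \sigma_k(\nabla^2u)\in L^1(\Omega)\big\}.
\]
For $u\in\Phi_0(\Omega)$ we write
\[
\Omega_t=\{u<t\},\qquad\mu(t)=\int_{\Omega_t}\sigma_k(\nabla^2u)\,dx,\qquad I_k[u]=\int_\Omega(-u)\,\sigma_k(\nabla^2u)\,dx .
\]
Some statements are more precise under the additional condition
\begin{equation}\label{good}
\Omega\text{ is convex,\quad or star-shaped up to a translation,\quad or }\hat\zeta_{k-1}(\Omega)=\zeta_{k-1}(\Omega).
\end{equation}

\begin{prop}\label{radius}
Let $u\in\Phi_0(\Omega)$. There is a nondecreasing function $r\colon(\min u,0)\to(0,R]$ such that, for $\min u<t_1<t_2<0$,
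\begin{gather}
r(t_2)\ge\hat\zeta_{k-1}(\Omega_{t_1})\ge\zeta_0(\Omega_{t_1}),\label{vol}\\
c_k\,r(t_1)^{n-k}(t_2-t_1)^k\le\mu(t_2+)\,\big(r(t_2)-r(t_1)\big)^k,\label{key}
\end{gather}
and $r(t)\le\zeta_{k-1}(\Omega_t)$ at every regular value $t$. If \eqref{good} holds, then $r(t)=\zeta_{k-1}(\Omega_t)$ at every regular value. In this case, if $k<n$, we also have $\zeta_{k-1}(\Omega_t)\le\zeta_k(\Omega_t)$.
\end{prop}

\begin{proof}
\emph{Step 1: approximation.} Suppose first that $\Omega$ is $(k-1)$-convex. If $d$ is a smooth defining function, negative in $\Omega$, and $b$ is large, then $\varrho=e^{bd}-1$ has Hessian in $\Gamma_k$ near $\de\Omega$. This follows from the identity $\sigma_j(A+\lambda\,\nu\otimes\nu)=\sigma_j(A)+\lambda\,\sigma_{j-1}(A|_{\nu^\perp})$. If $\Omega$ is star-shaped with gauge $\gamma$, we take instead $\varrho=\gamma^b-1$, whose Hessian lies in $\Gamma_k$ in all of $\R^n\setminus\{0\}$.

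Let $0<\eps<1/6$, and let $K\subset\Omega$ be a compact set so large that $\varrho$ is smooth with $\nabla^2\varrho\in\Gamma_k$ in $\overline\Omega\setminus K$. Choose $\lambda>0$ with $\lambda\varrho<\min u-1$ on $K$, and put $K'=\{\lambda\varrho\le-\eps\}$. Mollifying $u-4\eps$ and adding a small multiple of $|x|^2$, we find $\tilde u$, smooth near $K'$, with $\nabla^2\tilde u\in\Gamma_k$ and $\|\tilde u-u+4\eps\|_{C^2(K')}<\eps$. Let $\kappa_\eps$ be smooth and convex, with $\kappa_\eps(\tau)=|\tau|$ for $|\tau|\ge\eps$. Define
\[
w=\tfrac12\big(\tilde u+\lambda\varrho+\kappa_\eps(\tilde u-\lambda\varrho)\big)\ \text{ in }K',\qquad w=\lambda\varrho\ \text{ elsewhere}.
\]
Then $w$ is smooth, $\{w<0\}=\Omega$, $w=\tilde u$ on $K$, and $w\ge u-5\eps$ in $\Omega$. By the convexity of $\Gamma_k$, we have $\nabla^2w\in\Gamma_k$ in $\overline\Omega$, and in all of $\R^n$ in the star-shaped case. An arbitrarily small perturbation with compact support in $\Omega$ makes $w$ a Morse function in $\overline\Omega$. If $\Omega$ is not star-shaped, we also modify $w$ outside a neighborhood of $\overline\Omega$, keeping it positive there, so that it satisfies the hypotheses of Theorem \ref{geo}.

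If $\Omega$ is convex, we use the star-shaped construction on a smooth convex set with positive curvatures lying between $K$ and $\Omega$.

In all cases we obtain functions $w_i$ to which Theorem \ref{geo} applies, such that $w_i\to u$ in $C^2_{\rm loc}(\Omega)$, $w_i\ge u-1/i$ in $\Omega$, $\{w_i<0\}\subset\Omega$, $\nabla^2w_i\in\Gamma_k$ in $\{w_i\le0\}$, and $\zeta_m(\{w_i<0\})\le R$.

\emph{Step 2: the inequality for $w_i$.} Let $g_i$ and $r_i$ be given by Theorem \ref{geo}, and let $\mu_i(t)=\int_{w_i<t}\sigma_k(\nabla^2w_i)\,dx$. By \eqref{reilly} and $g_i\le h_m$, we have $r_i(t)\le\zeta_m(\{w_i<t\})$ at regular values $t\le0$. In particular $r_i(0)\le R$. Under \eqref{good} we have $g_i=h_m$ a.e. in $\{w_i<0\}$, and so $r_i(t)=\zeta_m(\{w_i<t\})$. In the first two cases of \eqref{good} this is the last assertion of Theorem \ref{geo}. In the third it is forced by (a) at $t=0$.

By (a) and Corollary \ref{chain}, $r_i>0$ on $(\min w_i,0)$. By the coarea formula $r_i$ is locally absolutely continuous there, with
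\[
n\omega\,r_i^{n-k}r_i'=\int_{w_i=t}\frac{g_i}{|\nabla w_i|}.
\]
We now use H\"older's inequality as in \cite{Ta,Tso,DG}, but with the weight $g_i$. By \eqref{reilly} and (b), for almost every $t$,
\begin{equation}\label{holder}
\mu_i(t)\ge\frac{c_k}{n\omega}\int_{w_i=t}g_i|\nabla w_i|^k\ge\frac{c_k}{n\omega}\,\frac{\big(\int_{w_i=t}g_i\big)^{k+1}}{\big(\int_{w_i=t}g_i/|\nabla w_i|\big)^k}\ge\frac{c_k\,r_i^{n-k}}{(r_i')^k}.
\end{equation}
Since $r_i$ and $\mu_i$ are nondecreasing, they satisfy \eqref{key}.

\emph{Step 3: the limit.} By Helly's theorem, a subsequence of $r_i$ converges pointwise to a function $r$. For $t_1<t_2<0$ and large $i$,
\[
\Omega_{t_1}\subset\{w_i<t_2\}\subset\Omega_{t_2+1/i}.
\]
The first inclusion, (a) and Corollary \ref{chain} give \eqref{vol}. The second gives $\limsup\mu_i(t_2)\le\mu(t_2+)$, hence \eqref{key}. If $t$ is a regular value of $u$, then $\{w_i=t\}\to\{u=t\}$ in $C^2$, and the remaining assertions pass to the limit. For the last one, note that when $g_i=h_m$, inequality (b) reads $\zeta_k\ge\zeta_{k-1}$ and holds at all regular values by continuity.
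\end{proof}

\begin{definiz}\label{sym}
With $r$ as in Proposition \ref{radius}, the \emph{symmetrand} of $u$ is $u^\star(x)=U(|x|)$, $x\in\overline{\Omega^\star}$, where
\[
U(\rho)=\sup\{t\in(\min u,0):\ r(t)\le\rho\},\qquad\sup\emptyset=\min u .
\]
Its Hessian integral is $I_k[u^\star]=c_k\int_0^R\rho^{n-k}\,U'(\rho)^{k+1}\,d\rho$.
\end{definiz}

The last expression is the usual value of $I_k$ on smooth radial functions. If \eqref{good} holds and $u\in C^n(\Omega)$, Sard's theorem shows that $u^\star$ is exactly the symmetrand of Talenti and Tso. In general we do not claim that $r$ is unique, and what follows holds for any choice.

We have $U(0+)=\min u$, $U(R)=0$ and $B_{r(t-)}\subset\{u^\star<t\}\subset B_{r(t)}$. Hence \eqref{vol} gives
\begin{equation}\label{norms}
|\Omega_t|\le|\{u^\star<t\}|\quad(t\le0),\qquad\|u\|_{L^p(\Omega)}\le\|u^\star\|_{L^p(\Omega^\star)}\quad(1\le p\le\infty).
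\end{equation}
If $U(\rho_1)<t_1<t_2<U(\rho_2)$, then $\rho_1<r(t_1)\le r(t_2)\le\rho_2$. So \eqref{key} implies
\[
c_k\,\rho_1^{n-k}\big(U(\rho_2)-U(\rho_1)\big)^k\le\mu(U(\rho_2))\,(\rho_2-\rho_1)^k,\qquad0<\rho_1<\rho_2\le R .
\]
Thus $U$ is locally Lipschitz in $(0,R]$, it is absolutely continuous in $[0,R]$, and
\begin{equation}\label{ode}
c_k\,\rho^{n-k}\,U'(\rho)^k\le\mu(U(\rho))\qquad\text{for a.e. }\rho\in(0,R).
\end{equation}

\begin{theo}[P\'olya-Szeg\H o inequality]\label{thps}
For every $u\in\Phi_0(\Omega)$,
\[
I_k[u]\ge I_k[u^\star].
\]
Suppose moreover that \eqref{good} holds, $k<n$, and $u$ is smooth with $\nabla^2u\in\Gamma_k$ in $\Omega$. Then equality holds if and only if $\Omega=\Omega^\star$ and $u=u^\star$, up to a translation.
\end{theo}

\begin{proof}
By Fubini's theorem and \eqref{ode},
\[
I_k[u]=\int_{\min u}^0\mu(t)\,dt=\int_0^R\mu(U(\rho))\,U'(\rho)\,d\rho\ge I_k[u^\star].
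\]

Assume equality, under the additional hypotheses. Near a regular value $t$, the function $r(t)=\zeta_{k-1}(\Omega_t)$ is smooth with $r'>0$. The chain \eqref{holder} holds for $u$ with weight $h_{k-1}$, and it must consist of equalities. So $|\nabla u|$ is constant on $\de\Omega_t$, and $\zeta_k(\Omega_t)=\zeta_{k-1}(\Omega_t)=r$.

By Proposition \ref{radius}, the inequality $\zeta_k\ge\zeta_{k-1}$ persists under small compactly supported perturbations of $u$. The first variation of $\zeta_j$ with normal velocity $\varphi$ is $(n\omega)^{-1}\zeta_j^{j+1-n}\int h_j\varphi$. Hence $rh_k=h_{k-1}>0$ on $\de\Omega_t$, and \eqref{newton} gives $rh_{k-1}\ge h_{k-2}$. The two sides have the same integral, so equality holds in \eqref{newton} and $\de\Omega_t$ is umbilical. Thus $\Omega_t$ is a union of balls of radius $r$, and there is only one because $\zeta_{k-1}(\Omega_t)=r$.

By Sard's theorem and monotone limits, all the sets $\{u<t\}$ and $\{u\le t\}$ with $\min u<t<0$ are balls. Since $\Delta u>0$, the strong maximum principle and Hopf's lemma show that all these values are regular. The balls are concentric, because $|\nabla u|$ is constant on their boundaries. The converse is clear.
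\end{proof}

\section{Comparison results}

\begin{theo}\label{thcomp}
Let $u\in\Phi_0(\Omega)$ solve \eqref{pb}, and extend $f$ by zero outside $\Omega$. Let
\begin{equation}\label{v}
v(x)=-\int_{|x|}^R\Big(\frac{\rho^{k-n}}{c_k}\int_{B_\rho}f^\#\,dy\Big)^{1/k}d\rho
\end{equation}
be the radial solution of $\sigma_k(\nabla^2v)=f^\#$ in $\Omega^\star$, $v=0$ on $\de\Omega^\star$. Then
\[
v\le u^\star\le0\quad\text{in }\Omega^\star .
\]
In particular, $|\{u<t\}|\le|\{v<t\}|$ for $t\le0$, and $\|u\|_{L^p(\Omega)}\le\|v\|_{L^p(\Omega^\star)}$ for $1\le p\le\infty$.
\end{theo}

\begin{proof}
By \eqref{norms}, $|\Omega_{U(\rho)}|\le|B_\rho|$. The Hardy-Littlewood inequality gives $\mu(U(\rho))\le\int_{B_\rho}f^\#\,dy$. Insert this in \eqref{ode}, take $k$-th roots, and integrate from $|x|$ to $R$.
\end{proof}

\begin{cor}\label{fk}
Let $u\in\Phi_0(\Omega)$ and $1\le p<\infty$. There is a radial function $v\in\Phi_0(\Omega^\star)\cap C^2(\overline{\Omega^\star})$ such that
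\[
\frac{I_k[u]}{\|u\|_p^{k+1}}\ge\frac{I_k[v]}{\|v\|_p^{k+1}},
\]
and the inequality is strict unless $\Omega$ is a ball.
\end{cor}

\begin{proof}
Let $v=V(|x|)$ be given by \eqref{v} with $|u^\star|^{p-1}$ in place of $f^\#$. This datum is continuous and positive at the origin, so $v$ is admissible and of class $C^2(\overline{\Omega^\star})$. Integration by parts and H\"older's inequality give
\[
\|u^\star\|_p^p=c_k\int_0^R\rho^{n-k}(V')^kU'\,d\rho\le I_k[v]^{\frac k{k+1}}I_k[u^\star]^{\frac1{k+1}},\qquad I_k[v]\le\|v\|_p\,\|u^\star\|_p^{p-1}.
\]
So the quotient of $v$ is at most that of $u^\star$. The latter is at most that of $u$, by Theorem \ref{thps} and \eqref{norms}.

In case of equality, $\|u\|_p=\|u^\star\|_p$. Then $r(t)=\zeta_0(\Omega_t)$ for almost every $t$. By \eqref{vol} and Corollary \ref{chain}, $\hat\zeta_1(\Omega_t)=\zeta_0(\Omega_t)$ for almost every $t$. For such $t$, take smooth sets $G_i\supset\Omega_t$ with $\zeta_1(G_i)\to\zeta_0(\Omega_t)$. The isoperimetric inequality forces $|G_i\setminus\Omega_t|\to0$. By lower semicontinuity of the perimeter, $\Omega_t$ is a ball up to a null set. Letting $t\uparrow0$, we see that $\Omega$ is a ball.
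\end{proof}

On a connected $(k-1)$-convex set, the principal eigenvalue $\lambda_k(\Omega)$ is the infimum of the quotient with $p=k+1$ over admissible functions in $C^2(\overline\Omega)$. It equals the quotient of an eigenfunction in $C^\infty(\Omega)\cap C^{1,1}(\overline\Omega)$ (see \cite{Wa}). Corollary \ref{fk} therefore gives the Faber-Krahn inequality
\[
\lambda_k(\Omega)\ge\lambda_k(\Omega^\star),\qquad\text{with equality only for balls.}
\]
Taking $p=1$ and the solution of \eqref{pb} with $f=1$, it gives the Saint-Venant inequality $\int_\Omega|u|\,dx\le\int_{\Omega^\star}|v|\,dx$, again with equality only for balls.

\subsection{The anisotropic case}
Let $n\ge3$ and $k=2$. Let $H$ be a norm, smooth away from the origin, such that $F=H^2/2$ has positive definite Hessian there. As in \cite{DG}, let $H^o$ be the polar norm, $\kappa=|\{H^o<1\}|$, and $P_H(G)=\int_{\de G}H(\nu)$. Put $A[u]=\nabla(F_\xi(\nabla u))$. The anisotropic mean curvature of the level sets of $u$ is $k_H=\dive H_\xi(\nabla u)$. In the plane, $\sigma_2(A[u])$ is the operator studied in \cite{DG}. Xia and Yin \cite[Theorem 1.3]{XY} proved that every smooth bounded domain $G$ satisfies
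\begin{equation}\label{xy}
\frac1{n\kappa}\int_{\de G}\frac{|k_H|}{n-1}\,H(\nu)\ge\Big(\frac1{n\kappa}\inf\{P_H(G'):\ G'\supset G\text{ smooth and bounded}\}\Big)^{\frac{n-2}{n-1}}.
\end{equation}

\begin{theo}\label{thani}
Let $\Omega$ be a bounded Lipschitz open set with $P_H(\Omega)\le P_H(E)$ for all bounded $E\supset\Omega$, for example a convex set. Let $u\in C^{1,1}(\overline\Omega)$ be negative in $\Omega$ and zero on $\de\Omega$, and suppose that its critical values form a null set. Assume that, where $\nabla u\ne0$, $u$ is smooth and the eigenvalues of $A[u]$ lie in $\overline\Gamma_2$. Put $f=\sigma_2(A[u])$, $c=\binom n2\kappa$, and
\[
n\kappa R^{n-1}=P_H(\Omega),\qquad n\kappa\,r(t)^{n-1}=P_H(\Omega_t)\quad\text{at regular values }t .
\]
Then $r$ extends to a nondecreasing function on $(\min u,0)$, and the profile $U$ of Definition \ref{sym} satisfies
\[
\int_\Omega(-u)f\,dx\ge c\int_0^R\rho^{n-2}(U')^3\,d\rho,\qquad
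-U(\rho)\le\int_\rho^R\Big(\frac{\tau^{2-n}}c\int_0^{\kappa\tau^n}f^*\Big)^{1/2}d\tau ,
\]
where $f^*$ is the decreasing rearrangement of $f$. These are \eqref{ps} and \eqref{tal} for the symmetrand $U(H^o(x))$.
\end{theo}

\begin{proof}
Evaluate $H$ and its derivatives at $\nabla u\ne0$, and let $S=F_{\xi\xi}^{1/2}$. Then $A[u]$ is similar to $S\,\nabla^2u\,S$, and $\xi_0=S\nabla u/H$ is a unit vector with $S\xi_0=H_\xi$. Hence
\[
Hk_H=\tr A[u]-\nabla^2u(H_\xi,H_\xi)=\sigma_1\big((S\,\nabla^2u\,S)|_{\xi_0^\perp}\big)\ge0 .
\]
The Lipschitz field $Z_\eps=F_\xi(\nabla u)/(H^2+\eps^2)^{1/2}$ satisfies $H^o(Z_\eps)\le1$ and
\[
\dive Z_\eps=\frac{H^3k_H+\eps^2\tr A[u]}{(H^2+\eps^2)^{3/2}}\ge0
\]
where $\nabla u\ne0$. Its divergence vanishes almost everywhere on the critical set. Let $t$ be regular, let $G$ be a union of components of $\Omega_t$, and let $G\subset E\subset\Omega$. Then
\[
P_H(E)\ge\int_E\dive Z_\eps\,dx\ge\int_G\dive Z_\eps\,dx\longrightarrow P_H(G)\qquad\text{as }\eps\to0 .
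\]
So $r$ is nondecreasing and $r\le R$. For bounded $G'\supset G$, submodularity of the perimeter and the hypothesis on $\Omega$ give $P_H(G')\ge P_H(G'\cap\Omega)\ge P_H(G)$. We apply \eqref{xy} to each component of $\Omega_t$, and sum using the subadditivity of $\tau\mapsto\tau^{(n-2)/(n-1)}$. With $g=k_HH(\nu)/(n-1)$, this gives the first of the relations
\[
\int_{u=t}g\ge n\kappa\,r^{n-2},\qquad\int_{u=t}\frac g{H(\nabla u)}=n\kappa\,r^{n-2}r',\qquad\int_{\Omega_t}f\,dx=\frac c{n\kappa}\int_{u=t}g\,H(\nabla u)^2 .
\]
The second is the first variation of $P_H$. The third follows from $2\sigma_2(\nabla Z)=\dive(Z\dive Z-\nabla_ZZ)$ with $Z=F_\xi(\nabla u)$.

These relations yield \eqref{holder} at almost every $t$, with $c$ in place of $c_k$. Since $r$ is monotone, \eqref{key} and \eqref{ode} follow. The Wulff inequality gives $|\Omega_t|\le\kappa\,r(t)^n$. We conclude as in the proofs of Theorems \ref{thps} and \ref{thcomp}.
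\end{proof}

\end{document}
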